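# Hyperbolic stationary measures and empty Fatou sets for conservative automorphism groups of complex surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every non-elementary group of automorphisms of a compact complex surface that preserves a smooth volume form has a hyperbolic stationary measure. This answers a question of Cantat and Dujardin. We also prove that the Fatou set of such a group is empty. The same argument shows that a non-elementary group of polynomial automorphisms of $\mathbb C^2$ has no Siegel ball, which answers a second question of theirs.

## 1. Introduction

Let $X$ be a compact complex surface. A countable group $\Gamma\subset\mathrm{Aut}(X)$ is *non-elementary* if its image in $\mathrm{GL}(H^2(X,\mathbb Z))$ contains a non-abelian free group. In that case $X$ is projective, and either $K_X^2<0$ or $X$ is a K3, Enriques or abelian surface [CD1]. By ping-pong, $\Gamma$ contains a free group of rank two whose non-trivial elements are *loxodromic*, that is, have positive entropy.

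A probability measure $\nu$ on $\Gamma$ is *admissible* if its support generates $\Gamma$ and $\log\|f\|_{C^1}+\log\|f^{-1}\|_{C^1}$ is $\nu$-integrable. If $\Gamma$ preserves a smooth positive volume form, the Lyapunov exponents of an ergodic $\nu$-stationary measure on $X$ are opposite. The measure is *hyperbolic* if they are non-zero.

Cantat and Dujardin ask the following in [CD1, §1].

**Question 1.** If $\Gamma$ is non-elementary and preserves a smooth volume form, does it have a hyperbolic stationary measure for some admissible $\nu$?

**Question 2** ([CD1, Question 1.14], restated in [N]). Can a non-elementary group $\langle f,g\rangle$ of polynomial automorphisms of $\mathbb C^2$ fix the origin and be locally conjugate there to a subgroup of $\mathrm{SU}(2)$?

### Previous results

- If $\Gamma$ contains a *parabolic* element, the volume is hyperbolic (Cantat–Dujardin [CD2, Theorem 1.3]). The proof uses invariant genus one fibrations. For tori, hyperbolicity follows from Furstenberg's theorem.
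- Without parabolic elements, Roda [Ro] classifies stationary measures *assuming* that they are hyperbolic.
- For the Painlevé VI group acting on the cubic surfaces $x^2+y^2+z^2+xyz=Ax+By+Cz+D$, Rebelo and Roeder [RR, Theorem K] show that bounded Fatou components have cyclic stabilizers. They must exclude countably many real hypersurfaces of parameters, in order to rule out fixed points in the Fatou set.

### New results

Let $J$ be the closure of the set of saddle periodic points, of elements of $\Gamma$, that have a transverse homoclinic point. This set is compact and $\Gamma$-invariant. It is non-empty by Katok's theorem [Ka], since the measure of maximal entropy of a loxodromic element is hyperbolic and has no atoms [C2].

**Theorem A.** *Let $\Gamma\subset \mathrm{Aut}(X)$ be non-elementary and preserve a smooth positive volume form. For every admissible $\nu$, at least one of the following holds:*

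*(a) the top Lyapunov exponent is positive on a set of positive volume;*

*(b) every ergodic $\nu$-stationary measure on $J$ is hyperbolic.*

*In particular, a hyperbolic ergodic $\nu$-stationary measure exists.*

It follows that (a) holds whenever $J$ has positive volume. Suppose that $\nu$ is finitely supported and there is no invariant curve. Then Theorem A and [Ro] give either (a), or a finite orbit, or an invariant hyperbolic measure whose stable and unstable conditionals are absolutely continuous on real curves. We do not prove that (a) always holds.

For a group $F$ of automorphisms of a complex surface $M$, let $\mathcal F(F)$ be the set of points having a neighbourhood $V$ on which $F$ is relatively compact in $\mathrm{Hol}(V,M)$.

**Theorem B.** *Let $F$ be a free group of rank two of automorphisms of a connected complex surface $M$, preserving a smooth positive volume form. Assume one of the following:*

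*(i) $M$ is compact and every $f\neq1$ in $F$ has positive entropy;*

*(ii) $M$ is not compact and, for every $f\ne1$ in $F$, the points with relatively compact $f$-orbit form a relatively compact set.*

*Then $\mathcal F(F)=\emptyset$.*

**Corollary C.**

1. *For $\Gamma$ as in Theorem A, the Fatou set is empty, and so are the strong and weak Fatou sets in the sense of [I, Ma]. For every loxodromic $f\in\Gamma$, the $\Gamma$-orbit of the support of its Green current $T^+$ is dense.*
2. *For a non-elementary group of polynomial automorphisms of $\mathbb C^2$, the set of points with bounded orbit has empty interior. So the answer to Question 2 is no.*
3. *For all parameters $(A,B,C,D)$, bounded Fatou components of the Painlevé VI group have cyclic stabilizers.*

### Method

Our argument loosely resembles Maegawa's proof that Fatou components of algebraically stable rational maps of $\mathbb P^2$ are Stein [Ma]. He upgrades a weak kind of normality to true normality, uses the Green current to exclude the exceptional case, and applies Hartogs-type propagation of convergence.

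Here we start from the vanishing of Lyapunov exponents. Section 2 upgrades it to uniform convergence on a ball. Section 3 propagates this convergence across the boundary of a Fatou component. In Section 5, Green currents force stable manifolds to cross. This gives normality along the leaves of a horseshoe, which we then spread to an open set.

The counting in Section 2 is in the spirit of [HKR], and the iterated commutators come from [Gh, LR]. We also borrow the Solovay–Kitaev expansion and Wiman–Valiron rescaling.

**Notation.** $\Delta_s$ is the disc of radius $s$, and $P_s=\Delta_s^2$. The supremum norm on either is $\|\cdot\|_s$. The projectivized tangent bundle is $\mathbb PTM$. A *commutator sequence* is a sequence $(g_j)$ such that $g_0,g_1$ generate a free group of rank two and $g_{j+1}=[g_j,g_{j-1}]$. Two consecutive terms never commute.

## 2. Zero exponents force convergence on a ball

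**Lemma 2.1.** *Let $F$ be a free group of rank two of volume-preserving automorphisms of a connected complex surface $M$. Let $m$ be a compactly supported $F$-invariant probability measure on $\mathbb PTM$, with projection $\mu$ to $M$. For $\mu$-almost every $z$, some commutator sequence in $F$ converges uniformly to the identity on a ball around $z$.*

*Proof.* Let $(\gamma_n)$ be the simple random walk on $F$. Consider the cocycle $c(\gamma,[v])=\log(|D\gamma\, v|/|v|)$. The function $c(s,\cdot)+c(s^{-1},\cdot)$ has integral zero on every $F$-invariant set. So the random ergodic theorem gives $c(\gamma_n,\cdot)=o(n)$ almost surely. One Lyapunov exponent therefore vanishes. Both do, because volume is preserved.

Fix a typical $z$, a small $\epsilon>0$, and a finite atlas around $\operatorname{supp}\mu$. For large $n$, with probability at least $1/2$, the matrices $L_k=D_z\gamma_k$ satisfy
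$$\|L_k^{\pm1}\|\le e^{\epsilon n}\qquad(0\le k\le n).$$
Put $r=e^{-4\epsilon n}$. For $|w|\le r$, set $w_k=L_k^{-1}(\gamma_k(z+w)-\gamma_k(z))$. Taylor's formula gives $|w_{k+1}-w_k|\le Ce^{3\epsilon n}|w_k|^2$. By induction,
$$\gamma_n(z+w)=\gamma_n(z)+L_n(w+o(r)).$$

Sort these elements $\gamma_n$ by the chart used at $\gamma_n(z)$, by the point $\gamma_n(z)$ up to $e^{-6\epsilon n}$, and by $L_n$ up to $e^{-2\epsilon n}$. There are $O(e^{48\epsilon n})$ classes. If $\gamma,\gamma'$ are in the same class, then $\gamma'^{-1}\gamma=\mathrm{id}+o(r)$ on $B(z,r/2)$.

By Kesten's bound, each element of $F$ has probability at most $(\sqrt3/2)^n$ at time $n$. So, for $\epsilon$ small, some class has exponentially many elements. A commuting subset of $F$ contains at most $4n+1$ elements of length at most $2n$. Hence there are non-commuting $g_0,g_1\in F$ that are $o(r)$-close to the identity on $B(z,r/2)$.

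Rescale this ball to the unit ball $B_1$. The Cauchy estimates give the standard inequality [Gh, LR]
$$\sup_{B_{\rho-s}}|[g,h]-\mathrm{id}|\le \frac Cs\,\sup_{B_\rho}|g-\mathrm{id}|\,\sup_{B_\rho}|h-\mathrm{id}|,$$
valid when both suprema on the right are at most $s/C$. Fix $n$ large, and apply this with $s=2^{-j-2}$ at step $j$. By induction, $g_j\to\mathrm{id}$ on $B_{1/2}$. ∎

## 3. Proof of Theorem B

Suppose that $\mathcal F(F)$ has a component $U$. By the hypotheses, $\mathcal F(F)$ is relatively compact and $U\ne M$. These hypotheses pass to all subgroups of rank two.

**Step 1: reduction to $\mathrm{SU}(2)$.** Since $\mathcal F(F)$ has finite volume, the stabilizer $F_1$ of $U$ has finite index. Limits of elements of $F_1$ on $U$ preserve volume, so they are open maps. By Rouché's theorem they map $U$ into $U$. The same holds for limits of the inverses. So the closure $K$ of $F_1$ is a compact subgroup of $\mathrm{Aut}(U)$. It is a Lie group by Bochner–Montgomery.

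Since $U$ is connected and not compact, the orbits of $K$ have dimension at most $3$. A principal isotropy group acts faithfully and unitarily on the tangent space and fixes a normal vector. It therefore embeds in $\mathrm U(1)$, and $\dim K\le4$. The group $F_1\cap K^0$ is not abelian, so $[K^0,K^0]$ is $\mathrm{SU}(2)$ or $\mathrm{SO}(3)$.

Replace $F$ by a rank two subgroup of the commutator subgroup of $F_1\cap K^0$. Replace $U$ by the component of the new Fatou set that contains it. Proper closed subgroups of $\mathrm{SU}(2)$ are virtually abelian. So the closure $K$ of $F$ in $\mathrm{Aut}(U)$ is now $\mathrm{SU}(2)$ or $\mathrm{SO}(3)$.

**Step 2: convergence across the boundary.** Take the Haar measures on $K$-orbits in $\mathbb PTU$ whose base points tend to $\partial U$. These orbits leave every compact subset of $\mathbb PTU$. A limit is thus an $F$-invariant probability measure lying over $\partial U$. Lemma 2.1 gives a ball $B$ centred on $\partial U$ and a commutator sequence $g_j\to\mathrm{id}$ on $B$. By the identity theorem, $g_j\to1$ in $K$.

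Write $g_j=\exp(\delta_ju_j)$, with $u_j$ a unit imaginary quaternion and $0<\delta_j\to0$. For $g=\exp(\alpha u)$ and $h=\exp(\beta v)$,
$$[g,h]-1=2\sin\alpha\sin\beta\,(u\times v)(hg)^{-1}.$$
So $(u_j,u_{j+1},u_{j+2})$ is asymptotically orthonormal, and $\delta_{j+1}\sim2\delta_j\delta_{j-1}$. In particular, $\delta_j^2\le\delta_{j+1}\le\delta_j/2$ for large $j$.

Choose a ball $B(a,\rho)\subset U$, with closure in $B$, whose boundary meets $\partial U$. For fixed $s>0$ we have $|g_j^{\pm1}-\mathrm{id}|=O(\delta_j)$ on $B(a,\rho-s)$. Fix $s$ small. Hadamard's three circles theorem gives
$$|g_j^{\pm1}-\mathrm{id}|\le C\delta_j^{15/16}\quad\text{on }B(a,\rho+s).\tag{3.1}$$

**Step 3: expansion.** Use the bi-invariant metric on $K$. An element within $3\delta_{j-1}$ of $1$ can be written as $\exp(t_0u_j)\exp(t_1u_{j+1})\exp(t_2u_{j+2})$, with $t_i=O(\delta_{j-1})$. By rounding, it is within $3\delta_j$ of a word
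$$w_j=g_j^{n_0}g_{j+1}^{n_1}g_{j+2}^{n_2},\qquad |n_i|\,\delta_{j+i}=O(\delta_{j-1}).$$
By (3.1), the displacements of the letters of $w_j$ on $B(a,\rho+s)$ add up to at most
$$C\delta_{j-1}\delta_{j+2}^{-1/16}\le C\delta_{j-1}^{1/2}.$$

Choose $j_0$ so that the sum of these bounds over $j\ge j_0$ is less than $s/2$. Iterating the approximation, every element of the ball $O\subset K$ of radius $3\delta_{j_0-1}$ around $1$ is a limit of products $w_{j_0}\cdots w_j$. All these products map $B(a,\rho+s/2)$ into $B(a,\rho+s)$. By Montel's theorem and the identity theorem, every element of $F\cap O$ maps the first ball into the closure of the second.

Finitely many left translates of $F\cap O$ cover $F$. Hence $B(a,\rho+s/2)\subset\mathcal F(F)$. This ball meets $\partial U$, a contradiction. ∎

## 4. Green currents and Corollary C

Let $f$ be a loxodromic automorphism of a projective surface $X$, with entropy $\log d$. We use the following standard facts [C1, C2].

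- There are positive closed currents $T^\pm$ with continuous potentials and $(f^{\pm1})^*T^\pm=dT^\pm$. Their classes are nef, isotropic and non-proportional, and lie in $\mathrm{NS}(X)_{\mathbb R}$.
- For a Kähler form $\beta$, the forms $d^{-n}(f^n)^*\beta$ converge to a positive multiple of $T^+$.
- Let $D$ be a holomorphic disc and $\chi\geq 0$ a cut-off function on $D$ with $\int_D\chi T^+>0$. Then $S_n=d^{-n}f^n_*(\chi[D])$ converges to a positive multiple of $T^-$. The masses of $\partial S_n$ and $dd^cS_n$ tend to $0$.

Let $S,S'$ be images of $T^\pm$ under automorphisms, with non-proportional classes. Then $[S+S']$ is nef and big. Kodaira's lemma gives
$$S+S'+dd^c\psi=\beta+[E],\tag{4.1}$$
where $\beta$ is Kähler, $E$ is an effective real divisor, and $\psi$ is bounded above. Liouville's theorem for subharmonic functions then gives:

$(\ast)$ *$S$ and $S'$ cannot both vanish on an entire curve that is not contained in an algebraic curve.*

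**Lemma 4.1.** *Suppose that $F$ preserves a volume form and an open set $V$ of finite volume. Suppose that $V$ carries a bounded plurisubharmonic function that is smooth and strictly plurisubharmonic near some point. Then $\mathcal F(F)\neq\emptyset$.*

*Proof.* Let $V'$ be the set of points near which the Kobayashi–Royden metric of $V$ dominates a Hermitian metric. It is open and invariant, and non-empty by [Si]. Its components are hyperbolic, and $F$ acts by isometries of the Kobayashi distance of $V'$.

Take $z\in V'$ and $\delta>0$ such that the closed $3\delta$-ball around $z$ is compact. The $\delta$-balls around the points of $Fz$ have equal volume. So a maximal $2\delta$-separated subset of $Fz$ is finite. Therefore $F\cdot B(z,\delta)$ is relatively compact in $V'$, and Arzelà–Ascoli applies. ∎

*Proof of Corollary C.* (1) Let $V$ be the complement of the closure of $\Gamma\cdot\operatorname{supp}T^+$. Apply (4.1) to $T^+$ and a $\Gamma$-translate with non-proportional class. If $V\neq\emptyset$, then $\max(\psi,-C)$ satisfies the hypothesis of Lemma 4.1 for large $C$. This contradicts Theorem B. So $V=\emptyset$.

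Now argue as in [Ma]. Near a point of the weak Fatou set, a subsequence of $(f^n)$ converges locally uniformly off a discrete set. So $T^+$ vanishes off that set, and hence near the point. The weak Fatou set is invariant, so it lies in $V$. It contains the other two Fatou sets.

(2) The group contains a rank two free group whose non-trivial elements are conjugate to products of Hénon maps [La]. Passing to commutators, we may assume that the Jacobians are $1$. Hypothesis (ii) holds. The interior of the set of points with bounded orbit is bounded and invariant. It is empty by Lemma 4.1 and Theorem B.

(3) The cubic has at worst rational double points, so its invariant $2$-form extends without zeros to the minimal resolution $M$. The group is the free level two congruence subgroup of $\mathrm{PSL}_2(\mathbb Z)$. A non-cyclic subgroup contains a rank two free group whose non-trivial elements are hyperbolic. For such elements, the set of points with bounded orbit is compact [C3]. Apply Lemma 4.1 to the smooth part of the bounded component, and then Theorem B. ∎

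## 5. No convergence near a saddle

**Proposition 5.1.** *Let $X$ be a K3 or abelian surface, and let $\Gamma$ be a non-elementary group preserving the holomorphic $2$-form $\Omega$. Suppose that a $\Gamma$-invariant measure $m$ on $\mathbb PTX$ projects to $\Omega\wedge\overline\Omega$. Let $p$ be a saddle fixed point of $f\in\Gamma$ with a transverse homoclinic point. Then no commutator sequence in $\Gamma$ converges to the identity near $p$.*

A *symmetry* is a biholomorphism between open subsets of $X$ that preserves $\Omega$ and whose projectivized derivative preserves $m$. Let $\mathfrak g$ be the real Lie algebra of germs at $p$ of holomorphic vector fields whose real-time flows are symmetries. We will show that $\mathfrak g$ is finite-dimensional and that every symmetry close to the identity near $p$ lies in $\exp\mathfrak g$. Poincaré recurrence then gives the contradiction.

### 5.1. Coordinates and leaves

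There are coordinates $(x,y)\in P_{10}$, centred at $p$, in which
$$f(x,y)=\big(u(xy)\,x,\ u(xy)^{-1}y\big),\qquad \lambda:=u(0),\quad|\lambda|>1.\tag{5.1}$$
This is Birkhoff's normal form. Its convergence is due to Moser [Mo]; for complex coefficients it is a special case of [GS, Theorem 4.13]. Along an orbit segment of length $k$ in the chart, $xy=O(|\lambda|^{-k})$, and so
$$u(xy)^k=\lambda^k\big(1+O(k|\lambda|^{-k})\big).\tag{5.2}$$

The homoclinic point gives a horseshoe containing $p$. After shrinking the chart and rescaling, its local unstable manifolds provide graphs $L_\omega=\{y=\ell_\omega(x)\}\subset P_1$ over $\Delta_1$. They are indexed by $\omega\in\{0,1\}^{\mathbb N}$, and for some $0<\theta_1<\theta_2<1$ they satisfy:

- **(L1)** If $\omega,\omega'$ first differ at place $i$, then $C^{-1}\theta_1^i\le|\ell_\omega-\ell_{\omega'}|\le C\theta_2^i$.
- **(L2)** If $\omega_i=0$ for all $i>j$, then $f^{-n}(L_\omega)\subset\Delta_1\times\{0\}$ for some $n\le C(j+1)$.

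The upper bound in (L1) is the contraction of the graph transform. The lower bound holds because $O(i)$ backward iterates separate the two graphs by a definite amount. We call these graphs *horizontal leaves*. The *vertical leaves* are defined in the same way from $f^{-1}$.

By (L1), the Bernoulli measure induces, on each slice of either family, a measure giving mass $O(\rho^a)$ to discs of radius $\rho$, for some $a>0$.

**Lemma 5.2.** *There is $\gamma\in\Gamma$ such that $\gamma W^s(p)$ has a transverse intersection with $W^s(p)$. The same holds for $W^u(p)$.*

*Proof.* We adapt an argument of [BLS]. The entire curve $W^s(p)$ contains infinitely many vertical leaves, so it is not contained in an algebraic curve. The current $T^+$ vanishes on it, since $f$ contracts $W^s(p)$ and multiplies $T^+$-mass by $d$. By $(\ast)$ and invariance, $T^-$ has positive mass on every neighbourhood of $p$ in $W^s(p)$. By continuity of the potentials, $T^-$ also has positive mass on nearby vertical leaves.

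Let $R$ be the Bernoulli average of the currents of integration on the vertical leaves. It has a continuous potential, and $R\wedge T^-\ne0$.

Choose $\gamma$ that does not preserve the ray of $[T^+]$. By $(\ast)$, some disc $D\subset\gamma W^s(p)$ has positive $T^+$-mass. Form the currents $S_n$ of Section 4. Integration by parts gives $R\wedge S_n\to cR\wedge T^-$ with $c>0$.

The potential of $R$ is pluriharmonic off the leaves and harmonic along each leaf. So some $f^n(D)$ has an isolated intersection with a leaf. It then meets all sufficiently close distinct leaves transversally [BLS, Lemma 6.4]. Some of these leaves lie in $W^s(p)$, so $f^n\gamma$ has the required property. For $W^u(p)$, use $f^{-1}$. ∎

**Scale $r$.** For small $r>0$, working *at scale $r$* means using the coordinates $(x,y)/r$, still written $(x,y)$. We write $V_H$ for the Hamiltonian field of $H$ with respect to $r^{-2}\Omega$.

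The horizontal leaves at scale $r$ are the graphs contained in $f^k(L_\omega)$, where $|\lambda|^{-k}$ is comparable to a small fixed multiple of $r$. In the rescaled coordinates they are graphs over $\Delta_{1/r}$ with $|y|\le1/2$. Their slopes over $\Delta_5$ are therefore $O(r)$. By (5.2), they satisfy (L1) with constants independent of $r$. They satisfy (L2), for the original chart, with $n\le C(j+\log(1/r))$. Vertical leaves at scale $r$ are defined in the same way.

The slices of these families have capacity bounded below. So the two-constants theorem gives $\alpha>0$, independent of $r$, with the following property:

$(\ast\ast)$ *If $|H|\le1$ on $P_5$ and $|H|\le\delta\le 1$ on the horizontal leaves over $\Delta_3$, then $\|H\|_1\le\delta^\alpha$. The same holds for vertical leaves.*

### 5.2. Two exponential shears

**Lemma 5.3.** *Let $\theta\in\mathbb C^*$, and use the form $d\xi\wedge d\eta$ on $P_1$. No measure on $\mathbb PTP_1$ that projects to Lebesgue measure is invariant under the real Hamiltonian flows of both $A=\theta e^\xi$ and $B=\theta e^\eta$.*

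*Proof.* Suppose that $m_0$ is such a measure. The Hamiltonians whose real flows preserve $m_0$ form a real Lie algebra. We have
$$\{A,A^aB^b\}=bA^{a+1}B^b,\qquad\{A^aB^b,B\}=aA^aB^{b+1}.$$
So this algebra contains $AB\,\mathbb R[A,B]$. At a point where $A\notin\mathbb R$, these functions realize every complex $2$-jet, by Hermite interpolation at $(A,B)$ and its conjugate.

Fix $Z\in\mathfrak{sl}_2(\mathbb C)$. Near such a point, we can thus find Hamiltonian fields $V_i$ preserving $m_0$, and smooth real functions $c_i$, with
$$\sum c_i(z)V_i(z)=0,\qquad \sum c_i(z)DV_i(z)=Z.$$
The $V_i$ are divergence free, so $\sum V_i(c_i)=0$.

Let $\widehat V_i$ be the lift of $V_i$ to $\mathbb PTP_1$, and let $\chi$ be a test function. Summing the identities $\int\widehat V_i(c_i\chi)\,dm_0=0$ shows that $m_0$ is invariant under the fibrewise flow of $Z$. So almost every fibre measure near the point is an $\mathrm{SL}_2(\mathbb C)$-invariant probability measure on $\mathbb P^1$. No such measure exists. ∎

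### 5.3. Normality along the leaves

Work at scale $r$. A holomorphic function $H$ on $P_5$ is *$(r,t)$-realized* if $|H|\le1$ and some symmetry $g$ satisfies
$$|g-\mathrm{id}-tV_H|\le t^{3/2}\quad\text{on }P_5.$$
We view the restriction of $H$ to a leaf as a function on $\Delta_5$.

**Lemma 5.4.** *There are $\kappa,r_0,C_0>0$ with the following property. If $t^\kappa\le r\le r_0$ and $H$ is $(r,t)$-realized, then its restriction $h$ to any leaf at scale $r$ satisfies*
$$\|h\|_3\le C_0\|h\|_1+t^\kappa .$$

*Proof.* We fix a small $\sigma>0$, and then a much smaller $\kappa>0$. The constants $C$ in exponents below are independent of both.

Suppose the statement fails for this $\kappa$. Then there is a sequence of counterexamples with $r,t\to0$, $\|h\|_3\ge t^\kappa$ and $\|h\|_3/\|h\|_1\to\infty$. By symmetry, assume that the leaves are horizontal.

*Step 1: $h$ looks like an exponential somewhere.* Let $N(s)$ be the right derivative of the convex function $\Lambda(s)=\log\|h\|_{e^s}$. On $I=[\log3,\log3.5]$ we have $N\to\infty$ uniformly and $N=O(\log(1/t))$.

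The monotone function $1/N$ has total variation $o(1)$ on $I$. By the Hardy–Littlewood maximal inequality, some $s$ in the middle third of $I$ satisfies
$$|1/N(s')-1/N(s)|\le o(1)\,|s'-s|\qquad(s'\in I).$$
With $N=N(s)$, this gives $\Lambda(s+b/N)=\Lambda(s)+b+o(1)$ for real $|b|\le3$.

Let $\zeta$ be a point of maximum modulus of $h$ on the circle of radius $e^s$. Put $a=h(\zeta)$, so that $|a|\ge t^\kappa$. The function $e^{-\xi}h(\zeta e^{\xi/N})/a$ equals $1$ at $0$ and has modulus at most $1+o(1)$ on $\Delta_3$. It therefore tends to $1$. Hence
$$h(\zeta+\zeta\xi/N)=a(e^\xi+o(1)),\qquad|\xi|\le2.\tag{5.3}$$

*Step 2: transport to the unstable axis.* Truncate the code of the leaf at depth $O(\kappa\log(1/t))$, so that the leaf moves by at most $t^{2\kappa}$. This preserves (5.3). By (L2), some $f^{-n}$ with $n=O(\kappa\log(1/t))$ now maps the leaf into the axis $\Delta_1\times\{0\}$ of the original chart.

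The induced map $\vartheta:\Delta_4\to\Delta_1$ is univalent, and $|\vartheta'|\ge t^{C\kappa}$. Put $x_0=\vartheta(\zeta)$ and $\varrho=\vartheta'(\zeta)\zeta/N$. Then $\varrho\to0$ and $|\varrho|\ge t^{C\kappa}$. By Koebe's distortion theorem, $G=H\circ f^n$ satisfies, in the original chart,
$$G(x_0+\varrho\xi,0)=a(e^\xi+o(1)),\qquad |\xi|\le3/2.\tag{5.4}$$
Moreover, $G$ is defined and $t^{-C\kappa}$-Lipschitz on the $t^{C\kappa}$-neighbourhood of this disc.

*Step 3: crossing two copies.* By Lemma 5.2, after multiplying $\gamma$ on both sides by powers of $f$, the disc $\{0\}\times\Delta_1$ crosses its image under $\gamma$ transversally at a point $q$. So $(x,x\circ\gamma^{-1})$ are coordinates near $q$.

Choose $l$ with $|\lambda|^{-l}\asymp t^\sigma$. By (5.2), the map $(x\circ f^l,\ x\circ f^l\circ\gamma^{-1})$ sends a neighbourhood of $q$ of size $O(t^\sigma)$ biholomorphically onto $P_3$. On this neighbourhood set
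$$\xi=(x\circ f^l-x_0)/\varrho,\qquad\eta=(x\circ f^l\circ\gamma^{-1}-x_0)/\varrho .$$
On $\mathcal R=\{|\xi|,|\eta|<3/2\}$ we have
$$\Omega=b(1+o(1))\,d\xi\wedge d\eta,\qquad b=\mathrm{const}\cdot\varrho^2\lambda^{-2l}.$$

Let $\Psi_1=f^{n+l}$ and $\Psi_2=f^{n+l}\gamma^{-1}$. On $f^l(\mathcal R)$ and on $f^l\gamma^{-1}(\mathcal R)$ we have $y=O(t^\sigma)$. Since $\kappa\ll\sigma$, (5.4) and the Lipschitz bound give, on $\mathcal R$,
$$H\circ\Psi_1=a(e^\xi+o(1)),\qquad H\circ\Psi_2=a(e^\eta+o(1)).$$

Regard $\Psi_i$ as a map from the coordinates $(\xi,\eta)$ to the coordinates at scale $r$. It preserves $\Omega$. Its first two derivatives, and those of its inverse, are at most $t^{-C\sigma}$. Put $\tau=tr^2a/b$, so that $t^{1+C\sigma}\le|\tau|\le t^{1-C\sigma}$. On $\{|\xi|,|\eta|\le5/4\}$ we obtain
$$\Psi_i^{-1}g\Psi_i=\mathrm{id}+\tau(W_i+o(1))+O(t^{3/2-C\sigma}),$$
where $W_1,W_2$ are the Hamiltonian fields of $e^\xi,e^\eta$ for $d\xi\wedge d\eta$. Since $\sigma$ is small, $\tau\to0$ and the last term is $o(|\tau|)$.

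Pass to a subsequence with $\tau/|\tau|\to\theta$. For small $s$, the $\lfloor s/|\tau|\rfloor$-th iterates of these two symmetries converge to the time-$s$ flows of $\theta W_1$ and $\theta W_2$. Normalized and written in the coordinates $(\xi,\eta)$, the measure $m$ has a subsequential limit that projects to Lebesgue measure. This limit is invariant under both flows, contradicting Lemma 5.3. ∎

**Lemma 5.5.** *There is an integer $N$ and, for every small $r$, a set $E_r\subset P_1$ of $N^2$ points, with the following property. If $t^\kappa\le r$ and an $(r,t)$-realized $H$ vanishes on $E_r$, then $\|H\|_1\le Ct^{\kappa\alpha}$. Moreover, $\dim\mathfrak g\le2N^2$.*

*Proof.* Choose $N$ with $C_0(3/5)^N\le1/2$. For $N$ uniformly separated points $\zeta_i\in\overline\Delta_{1/2}$, Lagrange interpolation gives
$$\|h\|_1\le C\max_i|h(\zeta_i)|+(3/5)^N\|h\|_3.$$
By Lemma 5.4, the restriction $h$ of a realized function to a leaf therefore satisfies $\|h\|_3\le C\max_i|h(\zeta_i)|+2t^\kappa$.

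Fix $N$ codes. Let $E_r$ be the set of intersection points of the corresponding horizontal and vertical leaves. Apply the last inequality first to these $N$ vertical leaves, and then to every horizontal leaf. We get $|H|\le Ct^\kappa$ on all horizontal leaves over $\Delta_3$, and $(\ast\ast)$ gives the first claim.

Now take a finite-dimensional subspace of $\mathfrak g$, and fix $r$ small. The Hamiltonian of any element, scaled so that $|H|\le1$, is $(r,t)$-realized by its own flow for all small $t$. Letting $t\to0$ shows that it is determined by its values on $E_r$. So the subspace has real dimension at most $2N^2$. ∎

### 5.4. Normality on an open set

**Lemma 5.6.** *Let $g_n\ne\mathrm{id}$ be symmetries converging uniformly to the identity on a neighbourhood of $p$. Then there are $c_n>0$ such that a subsequence of $c_n(g_n-\mathrm{id})$ converges near $p$ to a non-zero element of $\mathfrak g$.*

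*Proof.* It suffices to find a small $\rho$ for which $\|g_n-\mathrm{id}\|_{2\rho}/\|g_n-\mathrm{id}\|_\rho$ has a bounded subsequence. Indeed, Montel's theorem then gives a non-zero limit. Its flow is a limit of iterates of the $g_n$, so it lies in $\mathfrak g$.

Suppose instead that this ratio tends to infinity for every small $\rho$. By the three circles theorem, the ratio is non-decreasing in $\rho$. Choose $r=r_n\to0$ so slowly that the ratio at $\rho=r^2$ still tends to infinity, and that $r\ge1/\log(1/\sup|g_n-\mathrm{id}|)$.

From now on we work at scale $r$, drop the index $n$, and take limits along a fixed non-principal ultrafilter. Put $\varepsilon=\|g-\mathrm{id}\|_1$. Then $\varepsilon\to0$ and $r=\varepsilon^{o(1)}$. Also $|g-\mathrm{id}|\le1$ on a bidisc whose radius tends to infinity. By three circles, $\|g-\mathrm{id}\|_s=\varepsilon^{1+o(1)}$ for every fixed $s>0$.

*Terminology.* A sequence of holomorphic functions, or of constants, is *moderate* if it is bounded by $\varepsilon^{-o(1)}$ on every fixed bidisc. It is *negligible* if, in addition, it is $O(\varepsilon^c)$ on $P_1$ for some $c>0$. By three circles, $P_1$ may be replaced by any fixed bidisc.

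A product of two moderate, non-negligible sequences is not negligible. Indeed, for each factor $A$, the plurisubharmonic functions $\log|A|/\log(1/\varepsilon)$ tend to $0$ in $L^1_{\rm loc}$, by compactness, Hartogs' lemma and the maximum principle.

*Step 1: a Hamiltonian.* Let $v=(g-\mathrm{id})/\varepsilon$. Since $g$ preserves $\Omega$, we have $d(\iota_vr^{-2}\Omega)=O(\varepsilon^{1-o(1)})$. Radial integration gives a moderate $H$ with $H(0)=0$ and
$$g=\mathrm{id}+\varepsilon V_H+O(\varepsilon^{2-o(1)})$$
on every fixed bidisc. The function $H$ is not negligible. By our assumption and the Cauchy estimates,
$$\|H\|_{4s}/\|H\|_s\to\infty\quad\text{for every fixed }s>0.\tag{5.5}$$

*Step 2: linear combinations.* Let $Q(T)=\sum q_jT^j$ be a real polynomial of bounded degree with moderate coefficients. Put $G=Q(f^*)H=\sum q_jH\circ f^j$. Let $A=\max(1,\|G\|_5,\max_j|q_j|)$ and $t=\varepsilon^{1/2}$. On $P_5$,
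$$\prod_j(f^{-j}gf^j)^{\lfloor q_jt/(A\varepsilon)\rfloor}=\mathrm{id}+tV_{G/A}+O(t^{2-o(1)}).$$
So $G/A$ is $(r,t)$-realized. By Lemma 5.4, uniformly over all leaves $L$,
$$\|G|_L\|_3\le C_0\|G|_L\|_1+\text{negligible}.\tag{5.6}$$

By linear algebra, we can choose $Q$ of degree at most $D=2N^2$, with $\max|q_j|=1$, so that $Q(f^*)H$ vanishes on $E_r$. By Lemma 5.5, $Q(f^*)H$ is negligible. Fix this $Q$.

*Step 3: only boundedly many weights matter.* Write $H=\sum_{w\in\mathbb Z}H_w$, where $H_w$ collects the monomials $x^ay^b$ with $a-b=w$. Then
$$\|H_w\|_s\le\|H\|_s,\qquad\|H_w\|_s\le2^{-|w|}\|H\|_{2s}.\tag{5.7}$$
By (5.1), $H_w\circ f=U^wH_w$, where $U=u(r^2xy)$.

Let $w=w_n$ be such that $H_w$ is not negligible. By (5.7), $|w|=o(\log(1/\varepsilon))$, so $Q(U^w)$ is moderate. The product $Q(U^w)H_w$ is a weight component of $Q(f^*)H$, so it is negligible. Therefore $Q(U^w)$ is negligible, and so is $Q(\lambda^w)$.

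For distinct such weights, the numbers $\lambda^w$ have moduli and mutual distances $\varepsilon^{o(1)}$. If there were $D+1$ of them, Lagrange interpolation would make the coefficients of $Q$ negligible. So the $(D+1)$-st largest of the numbers $\|H_w\|_1$ is negligible. Using (5.7) for the terms with $|w|>\log(1/\varepsilon)$, we get
$$H=\sum_{w\in S}H_w+\text{negligible},\qquad 1\le|S|\le D,\tag{5.8}$$
where no $H_w$ with $w\in S$ is negligible.

*Step 4: each $H_w$ with $w\in S$ satisfies (5.6).* Suppose first that $u$ is not constant. The image of $P_1$ under $\log(U/\lambda)$ then contains a disc around $0$ of radius $r^C=\varepsilon^{o(1)}$. If some $w\in S$ were non-zero, $Q$ would be negligible on a disc of radius $\varepsilon^{o(1)}$ around $\lambda^w$. This is again impossible by interpolation. So $S=\{0\}$, and (5.6) for $H$ implies (5.6) for $H_0$.

Suppose now that $u\equiv\lambda$. Apply Step 2 to the real polynomial
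$$R(T)=\prod_{w'\in S\setminus\{w\}}(T-\lambda^{w'})(T-\overline\lambda{}^{w'}).$$
We have $R(f^*)H=R(\lambda^w)H_w+\text{negligible}$, and $|R(\lambda^w)|=\varepsilon^{o(1)}$. So (5.6) holds for $H_w$.

*Step 5: contradiction.* Let $w\in S$. By symmetry assume $w\ge0$, and write $H_w=x^w\varphi(xy)$. By $(\ast\ast)$, $H_w$ is non-negligible on some horizontal leaf. On that leaf it vanishes to order at least $w$ at $x=0$. So (5.6) and Schwarz's lemma give $3^w\le2C_0$. In particular, $\varphi$ is moderate and not negligible.

By (L1) and the slope bound, we can choose a horizontal leaf $y=\ell(x)$ with $\ell$ tending to a constant $c\ne0$. On this leaf, (5.6) gives
$$\|\varphi\|_{5|c|/2}\le C\|\varphi\|_{3|c|/2}.$$
Now $\|H_w\|_s=s^w\|\varphi\|_{s^2}$. By three circles, $\|H_w\|_{4s}\le C\|H_w\|_s$ for every small fixed $s$.

Summing over $S$ and using (5.7) and (5.8), we get $\|H\|_{4s}\le C\|H\|_s$. This contradicts (5.5). ∎

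### 5.5. Proof of Proposition 5.1

Suppose that a commutator sequence $(g_j)$ in $\Gamma$ converges to the identity near $p$.

*Step 1: $g_j=\exp v_j$ near $p$ for large $j$, with $v_j\to0$ in $\mathfrak g$.* Since $\mathfrak g$ is finite-dimensional, there is a real-linear projection $\pi$ from germs of vector fields onto $\mathfrak g$ that depends only on a finite jet at $p$. The implicit function theorem gives $v_j\to0$ in $\mathfrak g$ such that the symmetries $g_j'=\exp(-v_j)\circ g_j$ satisfy $\pi(g_j'-\mathrm{id})=0$. If infinitely many $g_j'$ differed from the identity, Lemma 5.6 would give a non-zero element of $\mathfrak g\cap\ker\pi$. This is impossible.

*Step 2: the $v_j$ extend to an $f$-invariant open set.* Let $\mathcal N=\{|xy|<\delta\}\subset\mathbb C^2$, with $\delta$ small. Formula (5.1) defines an automorphism $\hat f$ of $\mathcal N$. Every orbit meets a fixed small bidisc, and does so during an interval of times. So the chart extends to a local biholomorphism $\Phi:\mathcal N\to X$ with $\Phi\hat f=f\Phi$. Since $\mathfrak g$ is finite-dimensional and $\hat f$-invariant, its elements extend to $\mathcal N$ in the same way.

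The set $\mathcal N$ is star-shaped. By analytic continuation, $g_j\Phi=\Phi\exp v_j$ near any given point of $\mathcal N$, once $j$ is large.

Let $\tau$ be a germ of biholomorphism between two points of $\mathcal N$ with $\Phi\tau=\Phi$. For large $j$, the previous identity shows that $\tau$ commutes with $\exp v_j$. Thus $\exp(\tau^*v_j)=\exp v_j$. The time-one map is injective near $0$ on the finite-dimensional space $\mathfrak g+\tau^*\mathfrak g$. So $\tau^*v_j=v_j$ for large $j$.

Let $\mathfrak h\subset\mathfrak g$ be the subalgebra of fields invariant under all such $\tau$. By finite dimension, finitely many $\tau$ suffice to define it. So $v_j\in\mathfrak h$ for large $j$. The algebra $\mathfrak h$ is $\hat f$-invariant, and its elements descend to the $f$-invariant open set $\Phi(\mathcal N)\subset X$.

*Step 3: recurrence.* The functions $\Omega(v,v')$, for $v,v'\in\mathfrak h$, span a finite-dimensional $f^*$-invariant complex space $\mathcal E$ of holomorphic functions on $\Phi(\mathcal N)$. This open set has finite volume. By Poincaré recurrence, all eigenvalues of $f^*$ on $\mathcal E$ have modulus $1$.

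Fix $w\neq0$. The weight $w$ components at $p$ of elements of $\mathcal E$ form a quotient of $\mathcal E$. On it, $f^*$ is multiplication by $u(xy)^w$. The only possible eigenvalue is $\lambda^w$, which does not have modulus $1$. So this quotient is zero, and every element of $\mathcal E$ is a function of $xy$ near $p$.

The bracket $[v,v']$ is the Hamiltonian field of $\pm\Omega(v,v')$, and functions of $xy$ Poisson commute. Hence $[\mathfrak h,\mathfrak h]$ is abelian. By the Baker–Campbell–Hausdorff formula, $g_{j+2}$ and $g_{j+3}$ lie in $\exp[\mathfrak h,\mathfrak h]$ near $p$ for large $j$. They commute near $p$, and therefore on $X$. This contradicts the definition of a commutator sequence. ∎

## 6. Proof of Theorem A

We use the invariance principle of Ledrappier, Crauel and Avila–Viana ([Le, Cr, AV]; see [CD2, §7]) in the following form:

*If the exponents of a $\nu$-stationary measure $\mu$ vanish almost everywhere, then some $\Gamma$-invariant measure on $\mathbb PTX$ projects to $\mu$.*

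Indeed, all exponents of a stationary lift of $\mu$ to $\mathbb PTX$ vanish, so its ergodic components are invariant.

Suppose that (a) fails. Then there is a $\Gamma$-invariant measure on $\mathbb PTX$ over any invariant smooth volume form.

**Case 1: $X$ is a K3, Enriques or abelian surface.** Suppose that (b) also fails. Then there is a second invariant measure on $\mathbb PTX$, lying over $J$.

If $X$ is an Enriques surface, lift the group and both measures to the K3 cover. Since $X$ is projective, the subgroup preserving $\Omega$ has finite index. Replace $\Gamma$ by this subgroup, which does not change $J$.

Apply Lemma 2.1 to the second measure. We get a commutator sequence converging to the identity on a ball centred on $J$. This ball contains a saddle with a transverse homoclinic point, contradicting Proposition 5.1.

**Case 2: $K_X^2<0$.** We show that the failure of (a) is already impossible. The Ricci form $\varpi$ of the invariant volume is a closed $\Gamma$-invariant $(1,1)$-form, and $\int\varpi^2\ne0$. Let $U$ be a component of $\{\varpi^2\neq0\}$. Its stabilizer has finite index, so it contains a rank two free group $F$ whose non-trivial elements are loxodromic. Lemma 2.1 gives a commutator sequence $(g_j)$ in $F$ converging to the identity on a ball in $U$.

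The holomorphic isometries of the pseudo-Kähler manifold $(U,\varpi)$ form a Lie group $G$. Its topology is that of convergence of $1$-jets at one point [Ko, Chapter I]. So $g_j\in G^0$ for large $j$. Note that $G$ preserves the finite measure $|\varpi^2|$.

Let $\mathfrak l$ be the Lie algebra of $G$. Take $a,b,c\in\mathfrak l$ with $\mathrm{ad}\,a$ nilpotent. Along the flow of $a$, the function $\varpi(b,c)$ is polynomial in time. By Poincaré recurrence it is constant along this flow. Its Hamiltonian field is $\pm[b,c]$, so $[a,[b,c]]=0$. Thus every ad-nilpotent element centralizes $[\mathfrak l,\mathfrak l]$.

Let $\mathfrak l=\mathfrak s\ltimes\mathfrak r$ be a Levi decomposition. The factor $\mathfrak s$ has no non-zero nilpotent element, so it is compact. The elements of $[\mathfrak s,\mathfrak r]$ are ad-nilpotent, so
$$[\mathfrak s,\mathfrak r]=[\mathfrak s,[\mathfrak s,\mathfrak r]]=0.$$
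Hence some term of the derived series of $\langle g_j,g_{j+1}\rangle$ lies in a compact subgroup of $G$. It contains a rank two free group whose Fatou set contains $U$. This contradicts Theorem B.

So (a) or (b) holds. In case (a), some ergodic component of the volume is hyperbolic. In case (b), the non-empty compact invariant set $J$ carries an ergodic stationary measure, and this measure is hyperbolic. ∎

## References

- [AV] A. Avila, M. Viana, *Extremal Lyapunov exponents: an invariance principle and applications*, Invent. Math. 181 (2010).
- [BLS] E. Bedford, M. Lyubich, J. Smillie, *Polynomial diffeomorphisms of $\mathbb C^2$, IV*, Invent. Math. 112 (1993).
- [C1] S. Cantat, *Dynamique des automorphismes des surfaces K3*, Acta Math. 187 (2001).
- [C2] S. Cantat, *Dynamics of automorphisms of compact complex surfaces*, in Frontiers in Complex Dynamics, Princeton, 2014.
- [C3] S. Cantat, *Bers and Hénon, Painlevé and Schrödinger*, Duke Math. J. 149 (2009).
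- [CD1] S. Cantat, R. Dujardin, *Dynamics of automorphism groups of projective surfaces: classification, examples and outlook*, arXiv:2310.01303.
- [CD2] S. Cantat, R. Dujardin, *Hyperbolicity for large automorphism groups of projective surfaces*, arXiv:2211.02418.
- [Cr] H. Crauel, *Non-Markovian invariant measures are hyperbolic*, Stochastic Process. Appl. 45 (1993).
- [Gh] É. Ghys, *Sur les groupes engendrés par des difféomorphismes proches de l'identité*, Bol. Soc. Brasil. Mat. 24 (1993).
- [GS] X. Gong, L. Stolovitch, *Real submanifolds of maximum complex tangent space at a CR singular point, I*, arXiv:1602.08330.
- [HKR] S. Hurtado, A. Kocsard, F. Rodríguez Hertz, *The Burnside problem for $\mathrm{Diff}_\omega(S^2)$*, Duke Math. J. 169 (2020).
- [I] S. Ivashkovich, *On convergency properties of meromorphic functions and mappings*, arXiv:math/9804007.
- [Ka] A. Katok, *Lyapunov exponents, entropy and periodic orbits for diffeomorphisms*, Publ. Math. IHÉS 51 (1980).
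- [Ko] S. Kobayashi, *Transformation Groups in Differential Geometry*, Springer, 1972.
- [La] S. Lamy, *L'alternative de Tits pour $\mathrm{Aut}[\mathbb C^2]$*, J. Algebra 239 (2001).
- [Le] F. Ledrappier, *Positivity of the exponent for stationary sequences of matrices*, Lecture Notes in Math. 1186 (1986).
- [LR] F. Loray, J. Rebelo, *Minimal, rigid foliations by curves on $\mathbb{CP}^n$*, J. Eur. Math. Soc. 5 (2003).
- [Ma] K. Maegawa, *Steinness of the Fatou set for a rational map of the complex projective plane*, arXiv:math/0604060.
- [Mo] J. Moser, *The analytic invariants of an area-preserving mapping near a hyperbolic fixed point*, Comm. Pure Appl. Math. 9 (1956).
- [N] A. Nerrière, *Random dynamics of plane polynomial automorphisms*, arXiv:2605.02459.
- [RR] J. Rebelo, R. Roeder, *Dynamics of groups of automorphisms of character varieties and Fatou/Julia decomposition for Painlevé 6*, arXiv:2104.09256.
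- [Ro] M. Roda, *Classifying hyperbolic ergodic stationary measures on compact complex surfaces with large automorphism groups*, arXiv:2410.18350.
- [Si] N. Sibony, *A class of hyperbolic manifolds*, Ann. of Math. Stud. 100 (1981).
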